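\documentclass[12pt, reqno]{amsproc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb, amsmath, amsthm, enumitem}
\usepackage[colorlinks=true]{hyperref}

\setlist[enumerate]{itemsep=0.3ex, topsep=0.3ex, label={\rm(\arabic*)}}
\newtheorem{subtheorem}[subsubsection]{Theorem}
\newtheorem{sublemma}[subsubsection]{Lemma}
\newtheorem{subcorollary}[subsubsection]{Corollary}
\newtheorem{subremark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bH{\mathbb{H}}
\newcommand\id{\mathrm{id}}
\newcommand\GL{\mathrm{GL}}
\newcommand\GG{\mathcal{G}}
\newcommand\ZZ{\mathcal{Z}}
\newcommand\hf{\mathsf{h}}
\newcommand\cu{\mathsf{u}}
\newcommand\cv{\mathsf{v}}

\title[Components of spaces of hyperbolic maps]{Path components of spaces of hyperbolic maps with four-dimensional unstable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

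\begin{document}

\begin{abstract}
Let $M$ be a closed $4$-manifold, $f\colon M\to M$ an expanding map, and $\mathcal{E}(f)$ the space of expanding maps of $M$ topologically conjugate to $f$, with the $C^1$ topology.
We prove that $\mathcal{E}(f)$ has infinitely many path components, even after smoothly conjugate maps are identified.
In particular, there are expanding maps of the $4$-torus which cannot be deformed, through expanding maps, to a smooth conjugate of an affine one.
The same holds for Anosov diffeomorphisms of nilmanifolds with four-dimensional unstable bundle, and thus on the $5$-torus.

We also show that the space of source--sink diffeomorphisms of $S^4$ isotopic to the identity has infinitely many path components.
The corresponding space for $S^3$ is known to be connected.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

A structurally stable dynamical system keeps its topological type under every deformation through structurally stable systems.
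It is natural to ask whether, conversely, two such systems of the same topological type can be deformed into each other.
This question is tied to the topology of diffeomorphism groups, and its answer depends on the dimension.

The question is cleanest for classes of systems whose topological classification is complete.
By the work of M.~Shub~\cite{Shub} and M.~Gromov~\cite{Gromov}, see also~\cite{Dekimpe}, every expanding map of a closed manifold is topologically conjugate to an affine map of an infranilmanifold.
J.~Franks~\cite{Franks} and A.~Manning~\cite{Manning} proved the analogous statement for Anosov diffeomorphisms of tori and nilmanifolds.
F.~T.~Farrell and L.~Jones~\cite{FJ1, FJ2} discovered that in high dimensions such maps also exist on exotic tori, see also~\cite{FG2}.

The space of Anosov diffeomorphisms homotopic to a given automorphism $L$ was studied by F.~T.~Farrell and A.~Gogolev~\cite{FG}.
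They showed that it is connected for the $2$-torus and has infinitely many components in dimensions $\geq10$.
The components found there contain smooth conjugates $h\circ L\circ h^{-1}$ of $L$, and are distinguished by the topological isotopy class of $h$.
Whether other components exist is left open in that paper.

Another class with a complete classification consists of source--sink diffeomorphisms of spheres, the simplest Morse--Smale systems.
Their deformations were studied in connection with the problem of J.~Palis and C.~Pugh on arcs joining Morse--Smale systems, see the survey~\cite{MNP}.
C.~Bonatti, V.~Grines, V.~Medvedev and O.~Pochinka~\cite{BGMP} proved that the orientation preserving source--sink diffeomorphisms of $S^3$ form a connected space, and that this fails for $S^6$.

These results leave out dimension four.
Here the main recent progress on diffeomorphism groups is due to R.~Budney and D.~Gabai~\cite{BG1} and T.~Watanabe~\cite{Watanabe}.
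In particular, the \emph{barbell diffeomorphisms} of~\cite{BG1} generate subgroups of infinite rank in the smooth mapping class groups of $S^1\times D^3$ and $S^1\times S^3$, and by~\cite{BG2} in the topological mapping class group of $S^1\times D^3$.

In this paper we use barbell diffeomorphisms to answer the above question negatively for all three classes, when the unstable manifolds have dimension four, see Theorems~\ref{th:main} and~\ref{th:sphere}.

\subsection{Main result}
Let $M$ be a closed connected manifold.
A $C^1$ map $f\colon M\to M$ will be called \emph{hyperbolic} if it is either an expanding map or an Anosov diffeomorphism.
We write $TM=E^u\oplus E^s$ for its invariant splitting, so $E^s=0$ in the expanding case.
Say that $f$ \emph{has an affine model} if it is topologically conjugate to a hyperbolic affine map of an infranilmanifold.

Two hyperbolic maps will be called \emph{equivalent} if one of them can be joined to a $C^1$ conjugate of the other by a $C^1$-continuous path of hyperbolic maps.
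Thus non-equivalent smooth maps lie in distinct path components for every $C^r$ topology, $1\leq r\leq\infty$.
Our main result is proved in Section~\ref{sect:proof}:

\begin{subtheorem}\label{th:main}
Let $f\colon M\to M$ be a $C^\infty$ hyperbolic map which has an affine model and satisfies $\dim E^u=4$.
Then every $C^0$ neighborhood of $f$ contains infinitely many pairwise non-equivalent $C^\infty$ hyperbolic maps $g$ such that
\begin{enumerate}
\item $g=f\circ b$ for a diffeomorphism $b$ smoothly isotopic to $\id_M$;
\item $g=h\circ f\circ h^{-1}$ for a homeomorphism $h$ isotopic to $\id_M$.
\end{enumerate}
\end{subtheorem}

Topologically conjugate hyperbolic affine maps are smoothly conjugate, see Lemma~\ref{lm:affine}.
Hence at most one of the maps $g$ is equivalent to an affine map, and the classification theorems quoted above give the following.

\begin{subcorollary}\label{cor:main}
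Let $f$ be a $C^\infty$ expanding map of a closed connected $4$-manifold, or a $C^\infty$ Anosov diffeomorphism of a nilmanifold with $\dim E^u=4$.
Then the hyperbolic maps of this manifold topologically conjugate to $f$ form infinitely many path components which contain no $C^1$ conjugate of an affine map.
\qed
\end{subcorollary}

For example, this applies to the map $x\mapsto 2x$ of $T^4$, and to each Anosov automorphism of $T^n$, $n\geq5$, with exactly four eigenvalues outside the unit circle.

A diffeomorphism of $S^4$ is called \emph{source--sink} if it preserves orientation and its non-wandering set consists of one hyperbolic source and one hyperbolic sink.
Equivalence of such diffeomorphisms is defined as above, using paths of source--sink diffeomorphisms.
The next statement is proved in Section~\ref{sect:sphere}.

\begin{subtheorem}\label{th:sphere}
There are infinitely many pairwise non-equivalent $C^\infty$ source--sink diffeomorphisms of $S^4$, each smoothly isotopic to the identity.
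In particular, no two of them are joined by an arc without bifurcations.
\end{subtheorem}

\begin{subremark}\rm
Properties (1) and (2) in Theorem~\ref{th:main} show that neither the isotopy class of the map nor that of the conjugacy can distinguish our examples.
The obstruction is located at one periodic orbit.
The space of orbits in its punctured unstable manifold is $S^1\times S^3$, and a conjugacy induces a homeomorphism of this space.
Comparing orbit spaces at hyperbolic points is a classical idea: it underlies the Mather invariant of diffeomorphisms of the interval~\cite{Yoccoz} and the arguments of~\cite{BGMP}.
\end{subremark}

\subsection*{Structure of the paper}
Section~\ref{sect:prelim} collects notation and known facts.
In Section~\ref{sect:lin} we deform sources to their linear parts by homotheties.
This shows that a $C^1$ structure at a source determines an identification of its orbit space with $S^1\times S^3$, up to isotopy and a finite ambiguity, see Theorem~\ref{th:lin}.

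Since conjugacies are only continuous, we need a barbell diffeomorphism of $S^1\times S^3$ of infinite order in the \emph{topological} mapping class group.
It is constructed in Section~\ref{sect:hopf}, see Theorem~\ref{th:delta}.
In Section~\ref{sect:proof} we insert its powers near a periodic orbit and prove Theorem~\ref{th:main}.
Section~\ref{sect:sphere} deals with the sphere.

\section{Preliminaries}\label{sect:prelim}

Throughout, \emph{smooth} means $C^\infty$, and cohomology has real coefficients.

\subsection{The Hopf manifold}\label{sect:G}
Identify $\bR^4$ with the quaternions $\bH$, and put
\[
   t\colon\bR^4\to\bR^4, \quad t(x)=2x, \qquad\qquad X=(\bR^4\setminus0)/t\cong S^1\times S^3 .
\]
Let $\GG$ be the group of orientation preserving homeomorphisms of $\bR^4$ commuting with $t$, with the compact open topology.
Every germ at $0$ of an orientation preserving homeomorphism commuting with $t$ extends to a unique element of $\GG$.

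The homeomorphism group of a closed manifold is locally contractible~\cite{EK}.
Applying this to $X$ and lifting isotopies, we see that the identity path component of $\GG$ is open.

\subsection{Hyperbolic maps}\label{sect:hyp}
We will freely use the shadowing lemma, the cone criterion, structural stability, and the unstable manifold theorem, see~\cite{KH}.
In particular, along a $C^1$-continuous path of hyperbolic maps every conjugacy extends to a continuous path of conjugacies, and the local unstable manifold $W^u(p)$ of a periodic point varies continuously in the $C^1$ topology.
For an expanding map, $W^u(p)$ is just a neighborhood of $p$.

The following rigidity statement is well known, cf.~\cite{Shub, Walters, Dekimpe}.

\begin{sublemma}\label{lm:affine}
A topological conjugacy $z$ between hyperbolic affine maps $f_0$ and $f_1$ of infranilmanifolds is a diffeomorphism.
\end{sublemma}
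\begin{proof}
Lift all maps to the universal covers, which are nilpotent Lie groups $L_0$ and $L_1$, so that $z\circ f_0=f_1\circ z$.
The left translations in the deck group of $L_i$ form a lattice $\Lambda_i$, the maximal normal nilpotent subgroup of that group.
Hence $z(\lambda x)=\zeta(\lambda)z(x)$ for an isomorphism $\zeta\colon\Lambda_0\to\Lambda_1$, and $\zeta$ extends to $L_0\to L_1$ by Malcev's theorem.
So $z(x)=\zeta(x)r(x)$, where $r$ is $\Lambda_0$-invariant and thus has compact image.

The affine maps $\zeta\circ f_0$ and $f_1\circ\zeta$ induce the same homomorphism on $\Lambda_0$, whence $\zeta(f_0(x))=f_1(\zeta(x))\,c$ for a constant $c\in L_1$.
If $\alpha$ denotes the automorphism part of $f_1$, we get $r\circ f_0=c^{-1}\alpha(r)$.
Thus the image of $r$ is a compact invariant set of the hyperbolic affine map $y\mapsto c^{-1}\alpha(y)$.
The latter has a fixed point and is therefore conjugate to a hyperbolic linear map.
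Hence $r$ is constant.
\end{proof}

\begin{sublemma}\label{lm:periodic}
A hyperbolic map $f$ with an affine model has a periodic point $p$, of least period $m$ say, such that $f^m$ preserves the orientation of $W^u(p)$.
\end{sublemma}
\begin{proof}
Transporting an orientation of $E^u$ along a sufficiently fine closed pseudo-orbit gives a sign.
This sign is multiplicative under concatenation and is unchanged by shadowing.
Let $a$ be a periodic orbit.
Since $f$ is transitive, there is an arbitrarily fine closed pseudo-orbit $b$ which starts on $a$ and leaves a fixed neighborhood of $a$.
The closed orbit shadowing $a^{2n}b^2$ has positive sign.
For large $n$ it stays near $a$ during an interval longer than half of its length, but not all the time.
Hence it is not a multiple of a shorter orbit.
\end{proof}

\subsection{Functional cup products}\label{sect:cup}
We recall a form of the Hopf invariant due to N.~Steenrod~\cite{Steenrod}.
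By a \emph{target} we mean a pair $(Z,Z_0)$, where $Z$ is a manifold with $H^5(Z)=H^6(Z)=0$ and $Z_0$ is a contractible properly embedded submanifold.
Let $V$ be either $X$ or a closed oriented $4$-ball, $I$ a compact interval, and $W=V\times I$.
Then $H^3(W,\partial W)=H^2(V,\partial V)=0$.

Let $\cu,\cv\in H^3(Z)=H^3(Z,Z_0)$, and let $F\colon(W,\partial W)\to(Z,Z_0)$ be continuous.
Choose relative cocycles $a,b$ representing $\cu,\cv$, and relative cochains $c$ and $\alpha$ whose coboundaries are $a\cup b$ and $F^*a$ respectively.
Then the number
\[
    \hf_{\cu,\cv}(F)=\bigl\langle\, \alpha\cup F^*b-F^*c,\ [W,\partial W]\,\bigr\rangle
\]
does not depend on the choices.

\begin{sublemma}\label{lm:cup}
\begin{enumerate}
\item\label{cup:nat}
The number $\hf_{\cu,\cv}(F)$ is bilinear in $\cu,\cv$ and depends only on the homotopy class of $F$.
It is additive under concatenation along $I$.
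For a map of targets $\rho$ one has $\hf_{\cu,\cv}(\rho\circ F)=\hf_{\rho^*\cu,\rho^*\cv}(F)$.
\item\label{cup:int}
Suppose $F$ is smooth and $\cu,\cv$ are represented by closed forms $\omega_1,\omega_2$ which vanish near $Z_0$ and satisfy $\omega_1\wedge\omega_2=0$.
Then
\[
    \hf_{\cu,\cv}(F)=\int_W\alpha\wedge F^*\omega_2
\]
for every $2$-form $\alpha$ on $W$ with $d\alpha=F^*\omega_1$.
\end{enumerate}
\end{sublemma}
\begin{proof}
Statement~\ref{cup:nat} lists standard properties of functional products.
In~\ref{cup:int}, the case when $\alpha$ vanishes near $\partial W$ is the definition written in the de Rham complex, with $c=0$.
Since $F^*\omega_2$ also has a primitive vanishing near $\partial W$, adding a closed form to $\alpha$ does not change the integral.
\end{proof}

\subsection{Barbell diffeomorphism}\label{sect:barbell}
Regard $\bR^3$ as $\bR^3\times0\subset\bR^4$ and denote the first coordinate by $\ell$.
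Let $K_1,K_2\subset\bR^3$ be the closed unit balls with centers $c_1=(-3,0,0)$ and $c_2=(3,0,0)$.
Let $J$ be the segment $[-2;2]$ of the $\ell$-axis, and $K=K_1\cup J\cup K_2$.
For $0<\varepsilon<\frac14$ let $\Omega$ be the open $\varepsilon$-neighborhood of $K$ in $\bR^3$, and put
\begin{align*}
 U&=\Omega\times(-\varepsilon;\varepsilon)\cong\bR^4, &
 D_i&=\{v\in\bR^3 \mid |v-c_i|\leq\tfrac12\}\times(-\varepsilon;\varepsilon),\\
 B&=U\setminus(D_1\cup D_2), &
 R_i&=U\cap\{\,|\ell-(-1)^i|\leq\tfrac12\,\}.
\end{align*}
Thus $B$ is the interior of the barbell manifold $S^2\times D^2\,\natural\,S^2\times D^2$, and $R_1,R_2$ are two disjoint pieces of its bar.

Take a $2$-form of integral $1$ on $S^2$ concentrated near $c_i/|c_i|$.
Pull it back to $U$ by $(v,s)\mapsto(v-c_i)/|v-c_i|$, and cut it off inside $D_i$.
This gives smooth forms $\sigma_1,\sigma_2$ on $U$ with
\begin{equation}\label{equ:sigma}
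 \operatorname{supp}\sigma_1\subset\{\ell\leq-3\},\quad
 \operatorname{supp}\sigma_2\subset\{\ell\geq3\},\quad
 \operatorname{supp}d\sigma_i\subset D_i,\quad
 \int_{\partial K_i}\sigma_i=1 .
\end{equation}

We need only the following elementary properties of the barbell diffeomorphism.

\begin{sublemma}[{\cite{BG1}, \cite[\S2]{BG2}}]\label{lm:barbell}
There is a diffeomorphism $\beta$ of $U$ with compact support in $B$ such that
\begin{enumerate}
\item\label{bb:null}
for each $i=1,2$, it is isotopic to $\id_U$ by a smooth isotopy with compact support in $U\setminus D_i$;
\item\label{bb:int}
$\int_U\sigma_1\wedge(\beta^j)^*\sigma_2=j$ for all $j\in\bZ$.
\end{enumerate}
\end{sublemma}
\begin{proof}
It is shown in~\cite[\S2]{BG2} that the barbell diffeomorphism becomes isotopic to the identity when a $3$-handle is attached along either core sphere.
This is~\ref{bb:null}.
It is also shown there that it changes the class of the cocore disk of one sphere by plus or minus the class of the other sphere.
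As $\sigma_1,\sigma_2$ are dual to the two cocores, we get~\ref{bb:int} for $j=1$, after replacing $\beta$ with $\beta^{-1}$ if necessary.
Here we use that
\[
   \gamma\mapsto\int_U\sigma_1\wedge\gamma^*\sigma_2=\int_B\sigma_1\wedge(\gamma^*\sigma_2-\sigma_2)
\]
is a homomorphism on compactly supported diffeomorphisms of $B$, because they act trivially on $H^2(B)$.
This also gives~\ref{bb:int} for all $j$.
\end{proof}

\section{Linearization theorem}\label{sect:lin}

A \emph{source} is a germ of a $C^1$ map $\phi\colon(\bR^4,0)\to(\bR^4,0)$ such that $D\phi(0)$ has positive determinant and all its eigenvalues have modulus $>1$.
A \emph{marking} of $\phi$ is a germ of an orientation preserving homeomorphism $k\colon(\bR^4,0)\to(\bR^4,0)$ with
\[
     k\circ t=\phi\circ k .
\]
In a \emph{family} of marked sources $(\phi_s,k_s)$ the parameter $s$ runs over a compact space, all germs and the above relation are defined on a common neighborhood of $0$, and $\phi_s(x)$, $D\phi_s(x)$, $k_s(x)$ are continuous in $(s,x)$.

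\subsection{Main result}
Denote by $\Pi$ the set of classes $[\phi,k]$ of marked sources, two of them being identified when they are joined by a family over $[0;1]$.
The group $\pi_0\GG$ acts on $\Pi$ by $[\phi,k]\cdot\gamma=[\phi,k\circ\gamma]$.

\begin{subtheorem}\label{th:lin}
\begin{enumerate}
\item\label{lin:chart}
If $\psi$ is a germ of an orientation preserving $C^1$ diffeomorphism of $(\bR^4,0)$, then $[\psi\phi\psi^{-1},\psi k]=[\phi,k]$.
\item\label{lin:smooth}
Every linear source $A$ has a marking which is a homeomorphism of all of $\bR^4$, conjugates $t$ to $A$ everywhere, and is a smooth diffeomorphism on $\bR^4\setminus0$.
\item\label{lin:family}
Every family of sources parametrized by a disk admits a family of markings.
\item\label{lin:stab}
The stabilizer in $\pi_0\GG$ of each point of $\Pi$ has at most two elements.
\end{enumerate}
\end{subtheorem}
\begin{proof}
For a $C^1$ germ $\psi$ fixing $0$ consider the classical deformation to the linear part:
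\begin{equation}\label{equ:homothety}
    \psi^{\sigma}(x)=\tfrac1\sigma\,\psi(\sigma x)\quad(0<\sigma\leq1),
    \qquad
    \psi^0(x)=D\psi(0)x .
\end{equation}
Since $D\psi^\sigma(x)=D\psi(\sigma x)$, it is $C^1$-continuous in $\sigma$ and $\psi$, and keeps the derivative at $0$.

\ref{lin:chart}
Join $\psi$ to the identity by~\eqref{equ:homothety} followed by a path in $\GL^+_4(\bR)$, and apply this path to $(\phi,k)$.

\ref{lin:smooth}
A compact family in $\GL_4^+(\bR)$ consists of sources after multiplication by a large constant.
Hence there is a smooth path $A_s$ of linear sources from $t$ to $A$.
The closed manifolds $(\bR^4\setminus0)/A_s$ form a smooth bundle over $[0;1]$.
Lifting a trivialization of this bundle, we get a diffeomorphism of $\bR^4\setminus0$ which is isotopic to the identity and conjugates $t$ to $A$.
By equivariance it extends to a homeomorphism of $\bR^4$.

\ref{lin:family}
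Fix a parameter $s_0$ and put $A=D\phi_{s_0}(0)$.
For $s$ near $s_0$, a cut-off function turns $\phi_s$ into a global map $\bar\phi_s=A+r_s$ with the same germ, where $r_s$ is uniformly bounded and has a small Lipschitz constant.
As in the Hartman--Grobman theorem, $\bar\phi_s^{-n}\circ A^n$ converges, uniformly in $(s,x)$, to a homeomorphism conjugating $A$ to $\bar\phi_s$.
This homeomorphism fixes $0$ and is at a bounded distance from the identity, so it preserves orientation.
Together with~\ref{lin:smooth}, this gives markings for $s$ near $s_0$.

Two families of markings of the same sources differ by a continuous map into $\GG$.
So the local families define a principal $\GG$-bundle, and over a disk this bundle has a section.

\ref{lin:stab}
Suppose $\gamma$ stabilizes $[\phi,k]$, and let $(\phi_s,k_s)$ join $(\phi,k)$ to $(\phi,k\gamma)$.
Call this family \emph{even} or \emph{odd} according to the class of the loop $D\phi_s(0)$ in $\pi_1\GL_4^+(\bR)=\bZ_2$.

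Assume that it is even.
Deform the loop $\phi_s$ to $D\phi_s(0)$ by~\eqref{equ:homothety}, multiply it by a growing constant, and then contract it.
This extends $\phi_s$ to a family of sources over a $2$-disk.
Mark that family by~\ref{lin:family}, and let $k'_s$ be the resulting markings along the boundary, so that $k'_0=k'_1$.
Then $\gamma_s=(k'_s)^{-1}k_s$ is a path in $\GG$ with $\gamma_1=\gamma_0\gamma$.
Hence $[\gamma]=1$.

Assume now that $\gamma$ and $\gamma'$ both come from odd families.
Follow the family for $\gamma'$ by the family for $\gamma$ composed on the right with $\gamma'$.
We get an even family ending at $(\phi,k\gamma\gamma')$, so $[\gamma][\gamma']=1$.
In particular $[\gamma]^2=1$, and therefore $[\gamma']=[\gamma]$.
\end{proof}

\subsection{Sources on manifolds}\label{sect:manifolds}
Let $\phi$ be a $C^1$ germ on a $C^1$ manifold of dimension $4$, having a hyperbolic repelling fixed point $p$.
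Let $k$ be a germ of a homeomorphism from $(\bR^4,0)$ to this manifold with $k(0)=p$ and $k\circ t=\phi\circ k$.
In any $C^1$ chart centered at $p$ in which $k$ preserves orientation, the pair $(\phi,k)$ is a marked source.
By Theorem~\ref{th:lin}\ref{lin:chart}, its class $[\phi,k]\in\Pi$ does not depend on the chart and is preserved by $C^1$ conjugacies.

\section{Homeomorphisms of the Hopf manifold}\label{sect:hopf}

\subsection{Position of the barbell}
We will place the barbell in $X$ so that each half of the bar goes around $X$ and then passes through its own sphere.
Put $n_1=3$ and $n_2=1$.

\begin{sublemma}\label{lm:embedding}
For small $\varepsilon$ there is an orientation preserving smooth embedding $e\colon U\to\bR^4\setminus0$ with relatively compact image and the following properties.
\begin{enumerate}[label={\rm(E\arabic*)}]
\item\label{E:overlap}
If $t^{-n}e(u)=e(u')$ with $n>0$, then $n=n_i$, $u\in D_i$ and $u'\in R_i$ for $i=1$ or $i=2$.
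\item\label{E:transv}
The $3$-ball $t^{-n_i}e(K_i)$ meets the arc $e(J)$ transversally in exactly one point.
\item\label{E:lambda}
There is a smooth $t$-invariant function $\lambda\colon\bR^4\setminus0\to[0;1]$ such that $\lambda\circ e=0$ on $\{\ell\leq-\frac12\}$ and $\lambda\circ e=1$ on $\{\ell\geq\frac12\}$.
\end{enumerate}
\end{sublemma}
\begin{proof}
Let $r_i\in J$ be the point with $\ell=(-1)^i$.
Embed neighborhoods of $K_1$ and $K_2$ into disjoint small balls of $X$, preserving orientation.
Extend this over $J$ by an embedded arc whose interior meets the images of $K_1,K_2$ only as follows: at $r_i$ it crosses the image of $K_i$ transversally at the image of $c_i$.
The segment from $c_i$ to $r_i$ then becomes a loop in $X$, and we may prescribe its class in $\pi_1X=\bZ$.
A tubular neighborhood of the arc extends our map to an immersion of a neighborhood of $K$.
Let $e$ be its lift to $\bR^4\setminus0$, the two classes being chosen so that $e(r_i)=t^{-n_i}e(c_i)$.

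The only pairs of distinct points of $K$ identified in $X$ are $\{c_i,r_i\}$.
By compactness, for small $\varepsilon$ all pairs of distinct points of $\overline{U}$ identified in $X$ are close to these two.
This gives injectivity of $e$, \ref{E:overlap} and~\ref{E:transv}.
It also shows that $\overline U\cap\{\ell\leq-\frac12\}$ and $\overline U\cap\{\ell\geq\frac12\}$ have disjoint images in $X$, which gives~\ref{E:lambda}.
\end{proof}

Put $U_n=t^ne(U)$ and $B_n=t^ne(B)$.
By~\ref{E:overlap},
\begin{equation}\label{equ:disjoint}
     B_{n'}\cap U_n=\varnothing \qquad\text{for } n'<n .
\end{equation}
For a compactly supported diffeomorphism $\gamma$ of $U$ let $\gamma_n=t^ne\,\gamma\,e^{-1}t^{-n}$, extended by the identity to $\bR^4$.
The diffeomorphisms $\beta_n$ have disjoint supports accumulating only at $0$ and $\infty$.
Hence we get an element
\[
     \delta=\prod_{n\in\bZ}\beta_n\ \in\ \GG .
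\]

\subsection{Main result}
Consider the target $(Y,Y_0)=\bigl(\bH\setminus\{0,1\},\,(1;+\infty)\bigr)$.
Let $\cu,\cv\in H^3(Y)$ be the pull-backs of the generator of $H^3(S^3)$ under $y\mapsto y/|y|$ and $y\mapsto(y-1)/|y-1|$.
We write $\hf=\hf_{\cu,\cv}$.
For three distinct quaternions put
\[
     \rho(a,b,c)=(b-a)^{-1}(c-a)\in Y .
\]
This ratio does not change when $a,b,c$ are multiplied by the same positive number.
So each $h\in\GG$ defines a map
\[
    \Phi_h\colon X\times[1;2]\to Y,
    \qquad
    \Phi_h(x,s)=\rho\bigl(h(x/8),\,h(x/2),\,h(sx)\bigr).
\]
It equals $7/3\in Y_0$ for $s=1$ and $5\in Y_0$ for $s=2$.
Therefore
\[
     w(h)=\hf(\Phi_h)
\]
is defined and depends only on the class of $h$ in $\pi_0\GG$.
The idea of detecting barbells by a Hopf invariant in the configuration space of three points is that of the invariant $W_3$ of~\cite{BG1, BG2}, cf.\ also~\cite{Watanabe}.
The version $w$ is adapted to $X$ and can be computed directly.

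\begin{subtheorem}\label{th:delta}
$w(\delta^j)=\pm j$ for all $j\in\bZ$.
Hence $\delta$ has infinite order in $\pi_0\GG$.
\end{subtheorem}

\subsection{Proof of Theorem~\ref{th:delta}}
We will switch on the factors of $\delta^j$ one after another, which reduces the computation to a single copy of $U$.

\smallskip
1) \emph{There is a smooth family $b^{\tau,\nu}$, $(\tau,\nu)\in\bR\times[0;1]$, of diffeomorphisms of $U$ with common compact support such that $b^{\tau,\nu}=\id$ for $\tau\leq0$, $b^{\tau,\nu}=\beta^j$ for $\tau\geq1$, $b^{\tau,0}$ is fixed on $D_1$, and $b^{\tau,1}$ is fixed on $D_2$.}

Indeed, Lemma~\ref{lm:barbell}\ref{bb:null} gives paths $P_1,P_2$ from $\id$ to $\beta^j$, with $P_i$ fixed on $D_i$.
As $U\cong\bR^4$, the loop $P_1P_2^{-1}$ can be deformed by conjugation into a loop $P$ supported in a small ball in $B$.
Then $PP_2$ is fixed on $D_2$ and is homotopic to $P_1$ relative to the ends.
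This homotopy is the required family.

Put
\[
     H(u,\tau)=b^{\tau,\lambda(e(u))}(u),\qquad (u,\tau)\in U\times\bR .
\]
By~\ref{E:lambda}, $H(u,\tau)=u$ for $u\in D_1\cup D_2$, while for $u\in B$ we have
\begin{equation}\label{equ:H}
    H(u,\tau)\notin D_1 \ \text{ if } \ell(u)\leq-\tfrac12,
    \qquad
    H(u,\tau)\notin D_2 \ \text{ if } \ell(u)\geq\tfrac12 .
\end{equation}

\smallskip
2) \emph{Reduction to the ends $s=1,2$.}
For $x\in\bR^4\setminus0$ and $\tau\in\bR$ define a diffeomorphism of $\bR^4\setminus0$ by
\[
      G_{x,\tau}=\prod_{n\in\bZ}\bigl(b^{\tau-n,\lambda(x)}\bigr)_n .
\]
The factors with $n>\lfloor\tau\rfloor$ are trivial, and those with $n<\lfloor\tau\rfloor$ equal $\beta_n^j$.
So by~\eqref{equ:disjoint} all factors have disjoint supports.
Since $G_{tx,\tau+1}=t\,G_{x,\tau}\,t^{-1}$, the formula
\[
    F(x,s,\theta)=\rho\bigl(G(x/8),\,G(x/2),\,G(sx)\bigr),
    \qquad G=G_{x,\ \theta+\log_2|x|},
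\]
defines a smooth map $F\colon X\times[1;2]\times[-T;T]\to Y$.
If $T$ is large, then $F$ takes values in $Y_0$ for $\theta=-T$, and coincides with $\Phi_{\delta^j}$ for $\theta=T$.
Let $F_1$ and $F_2$ be its restrictions to $s=1$ and $s=2$.
By Lemma~\ref{lm:cup}\ref{cup:nat},
\begin{equation}\label{equ:w}
     w(\delta^j)=\hf(F_2)-\hf(F_1).
\end{equation}

\smallskip
3) \emph{Reduction to $U$.}
The maps $F_1,F_2$ involve $G_{x,\tau}$ only at points of the $t$-orbit of $x$.
If such a point lies in $t^ne(D_i)$, then $\lambda(x)=i-1$, so the $n$-th factor fixes it.
Hence the $n$-th factor can move a point of this orbit only if it lies in $B_n$.
It follows that $F_1$ and $F_2$ are constant, with values in $Y_0$, when $x$ is outside the copy of $B$ embedded in $X$.
For $x=e(u)$, $u\in B$, we get $G_{x,\tau}(t^nx)=t^ne(H(u,\tau-n))$.
Thus, in the coordinates $u$ and $\tau=\theta+\log_2|e(u)|$, we have $F_s=\rho_s\circ\Psi_s$ over $B$, where
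\begin{align*}
   \Psi_s(u,\tau)&=\bigl(H(u,\tau+3),\ H(u,\tau+1),\ H(u,\tau+1-s)\bigr)\in U^3,\\
   \rho_s(u_1,u_2,u_3)&=\rho\bigl(e(u_1)/8,\ e(u_2)/2,\ s\,e(u_3)\bigr),
   \qquad s=1,2.
\end{align*}

By~\ref{E:overlap}, the map $\rho_2$ is defined on all of $U^3$, and $\rho_1$ is defined on the open set
\[
    Z=\{(u_1,u_2,u_3)\in U^3 \mid (u_1,u_3)\in Z_1,\ (u_2,u_3)\in Z_2\},
    \qquad Z_i=U^2\setminus(D_i\times R_i).
\]
The set $Z$ contains the diagonal $Z_0\cong U$, and both $\rho_s$ send $Z_0$ to a point of $Y_0$.
Moreover, $\Psi_1(U\times\bR)\subset Z$.
Indeed, for $u\notin B$ its value lies in $Z_0$.
For $u\in B$, the coordinate $u_i$, $i=1,2$, can belong to $D_i$ only when $\tau<0$.
Then $u_3=u$, and~\eqref{equ:H} shows that $u\notin R_i$.

Let $V\subset U$ be a closed ball containing the supports of all $b^{\tau,\nu}$, and $W=V\times[-4;3]$.
Then $\Psi_s(\partial W)\subset Z_0$, and we claim that
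\begin{equation}\label{equ:local}
     \hf(F_s)=\hf(\rho_s\circ\Psi_s|_W).
\end{equation}
To see this, represent $\cu$ and $\cv$ using forms on $S^3$ concentrated near two opposite imaginary quaternions.
The resulting forms on $Y$ have disjoint supports and vanish near $Y_0$.
Apply Lemma~\ref{lm:cup}\ref{cup:int} to both sides of~\eqref{equ:local}, taking for $\alpha$ the primitive obtained by integration along the interval from its left end.
Both integrands vanish off the part lying over $B$, and on that part they coincide.
This proves~\eqref{equ:local}.

Since $U^3$ is contractible, we obtain $\hf(F_2)=0$.

\smallskip
4) \emph{Cohomology of $Z$.}
The set $U\setminus D_i$ is homotopy equivalent to $S^2$, and $U\setminus R_i$ to $S^0$.
By the relative K\"unneth formula, $Z_i$ has the cohomology of $S^3$.
As $R_1\cap R_2=\varnothing$, the Mayer--Vietoris sequence gives $\widetilde H^*(Z)=\widetilde H^*(Z_1)\oplus\widetilde H^*(Z_2)$.
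In particular, $(Z,Z_0)$ is a target.

Let $\chi_i$ be a smooth function of $\ell$ equal to $0$ for $\ell\leq(-1)^i-\frac14$ and to $1$ for $\ell\geq(-1)^i+\frac14$.
By~\eqref{equ:sigma} the forms
\[
    \omega_1=\sigma_1(u_1)\wedge d\chi_1(u_3),
    \qquad
    \omega_2=\sigma_2(u_2)\wedge d\chi_2(u_3)
\]
are closed on $Z$ and vanish near $Z_0$.
Also $\omega_1\wedge\omega_2=0$.
We claim that $\rho_1^*\cu=\pm[\omega_1]$ and $\rho_1^*\cv=\pm[\omega_2]$.

Indeed, $\rho=(b-a)^{-1}(c-a)$ and $\rho-1=(b-a)^{-1}(c-b)$.
In our case the factor $(b-a)^{-1}$ is a map from the contractible space $U^2$ into $\bH\setminus0$.
Hence $\rho_1^*\cu$ and $\rho_1^*\cv$ are induced by the maps
\[
    Z_i\to\bH\setminus0,\qquad (u_i,u_3)\mapsto e(u_3)-t^{-n_i}e(u_i),\qquad i=1,2 .
\]
By~\ref{E:transv}, this map has degree $\pm1$ on the sphere $\partial(K_i\times J)\subset Z_i$.
The integral of $\omega_i$ over the same sphere is $\pm\int_{\partial K_i}\sigma_i\int_Jd\chi_i=\pm1$, and the claim follows.

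\smallskip
5) \emph{The integral.}
Write $\Psi_1(u,\tau)=(u_1,u_2,u_3)$, and consider on $W$ the form
\[
     \alpha=\bigl(\chi_1(u_3)-1\bigr)\,\sigma_1(u_1)+\sigma_1(u).
\]
Then
\[
     d\alpha-\Psi_1^*\omega_1=\bigl(\chi_1(u_3)-1\bigr)\,d\sigma_1(u_1)+d\sigma_1(u).
\]
For $u$ in the interior of $D_1\cup D_2$ the right hand side is $\chi_1(u)\,d\sigma_1(u)=0$.
Let $u\in B$.
Then the second term vanishes.
The first one can be non-zero only if $u_1\in D_1$.
But in that case $u_3=u$ and $\ell(u)>-\frac12$ by~\eqref{equ:H}, so $\chi_1(u_3)=1$.
By continuity, $d\alpha=\Psi_1^*\omega_1$ on all of $W$.

Since $(\chi_1-1)\,d\chi_2=0$, we have
\[
     \alpha\wedge\Psi_1^*\omega_2=\sigma_1(u)\wedge\sigma_2(u_2)\wedge d\chi_2(u_3).
\]
For $\tau\leq0$ this form vanishes, because $u_3=u$ and $\sigma_1\wedge d\chi_2=0$.
For $\tau\geq0$ we have $u_2=\beta^j(u)$, while $u_3$ runs from $u$ to $\beta^j(u)$.
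Integrating first in $\tau$, we get
\[
   \int_W\alpha\wedge\Psi_1^*\omega_2
   =\int_U\bigl(\chi_2\circ\beta^j-\chi_2\bigr)\,\sigma_1\wedge(\beta^j)^*\sigma_2 .
\]
Now $\chi_2=0$ on the support of $\sigma_1$, and $\chi_2\circ\beta^j=1$ on the support of $(\beta^j)^*\sigma_2$.
So the integral equals $j$ by Lemma~\ref{lm:barbell}\ref{bb:int}.
By~\eqref{equ:local}, step 4) and Lemma~\ref{lm:cup}, this gives $\hf(F_1)=\pm j$.
The theorem now follows from~\eqref{equ:w}.
\qed

\section{Proof of Theorem~\ref{th:main}}\label{sect:proof}

Fix a periodic point $p$ of least period $m$ as in Lemma~\ref{lm:periodic}.
Take a chart $z=(x,y)\in\bR^4\times\bR^{d}$ centered at $p$, whose axes are tangent to $E^u$ and $E^s$.
If $f$ is expanding, then $d=0$ and the coordinate $y$ should be ignored.

First we make $f^m$ linear near $p$ by a homothety with a variable factor, as in~\cite[\S3]{KM}.
Let $\mu\colon\bR\to[0;1]$ be smooth, with $\mu=0$ near $0$ and $\mu=1$ on $[1;\infty)$.
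Replace $f^m(z)$ with $f^m(\sigma z)/\sigma$, where $\sigma=\mu(|z|/r)$ and the case $\sigma=0$ is understood as in~\eqref{equ:homothety}.
By Taylor's formula the new map is smooth and $O(r)$-close to the old one in $C^1$.
This change is realized by a $C^1$-small perturbation of $f$ near $f^{m-1}(p)$.
By structural stability it is enough to prove the theorem for the perturbed map.

So, after rescaling the chart and choosing suitable norms, we may assume that
\[
    f^m(x,y)=(Ax,Cy)\quad\text{on } Q=\{|x|\leq2,\ |y|\leq2\},
    \qquad \|A^{-1}\|,\|C\|\leq a<1 .
\]
We may also assume that $f^i(Q)\cap Q=\varnothing$ for $0<i<m$, and that over $Q$ the bundles $E^u,E^s$ are close to the coordinate planes.
Fix a marking $k$ of $A$ as in Theorem~\ref{th:lin}\ref{lin:smooth}.

\subsection{The invariant}
Let $g$ be a hyperbolic map and $h$ a homeomorphism with $h\circ f=g\circ h$.
Then $h$ maps the germ of $W^u(p)$ onto the germ of the unstable manifold of $h(p)$.
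By Section~\ref{sect:manifolds} we can put
\[
    c(g,h)=\bigl[\,g^m|_{W^u(h(p))},\ h\circ k\,\bigr]\in\Pi,
    \qquad
    S(g)=\{\,c(g,h)\mid h\circ f=g\circ h\,\}\subset\Pi .
\]

\begin{sublemma}\label{lm:S}
The set $S(g)$ is finite and depends only on the equivalence class of $g$.
\end{sublemma}
\begin{proof}
Invariance under $C^1$ conjugacy was noted in Section~\ref{sect:manifolds}.
Along a path $g_s$ of hyperbolic maps, each $h$ extends to a path $h_s$ of conjugacies.
By Section~\ref{sect:hyp} this gives a family of marked sources, so $c(g_s,h_s)$ is constant.

Let $\ZZ$ be the group of homeomorphisms commuting with $f$, and $\ZZ'$ the subgroup of those which fix $p$ and preserve the orientation of $W^u(p)$.
As $f^m$ has finitely many fixed points, $\ZZ'$ has finite index.
For $z\in\ZZ'$ we have $z\circ k=k\circ\gamma_z$ near $0$, with $\gamma_z\in\GG$, and
\[
      c(g,h\circ z)=c(g,h)\cdot\gamma_z .
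\]
Apply this to an affine model $g_0$ of $f$ with a conjugacy $h_0$.
By Lemma~\ref{lm:affine}, $h_0zh_0^{-1}$ is a diffeomorphism commuting with $g_0$, whence $c(g_0,h_0z)=c(g_0,h_0)$.
So all the classes $[\gamma_z]$ stabilize one point of $\Pi$, and by Theorem~\ref{th:lin}\ref{lin:stab} there are at most two of them.
The conjugacies from $f$ to $g$ form one coset $h\ZZ$, so $|S(g)|\leq2\,[\ZZ:\ZZ']$.
\end{proof}

\subsection{Insertion of the barbell}
Inserting a twist near a periodic orbit, where a long passage restores hyperbolicity, goes back to the constructions of~\cite{FJ1, FJ2}.

\begin{sublemma}\label{lm:insert}
For each $j\in\bZ$ there are a diffeomorphism $b$, smoothly isotopic to $\id_M$, and a homeomorphism $h$, both arbitrarily $C^0$-close to $\id_M$, such that $g=f\circ b$ is hyperbolic, $h\circ f=g\circ h$, and $c(g,h)=[A,k]\cdot\delta^{-j}$.
\end{sublemma}

This lemma implies Theorem~\ref{th:main}.
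Indeed, by Theorems~\ref{th:delta} and~\ref{th:lin}\ref{lin:stab}, the classes $[A,k]\cdot\delta^{-j}$ form an infinite set.
Hence the finite sets $S(g)$ take infinitely many values, and the corresponding maps are pairwise non-equivalent by Lemma~\ref{lm:S}.
Also $h$ is isotopic to $\id_M$ by~\cite{EK}.

\begin{proof}[Proof of Lemma~\ref{lm:insert}]
1) \emph{Construction.}
Put $\theta=k\beta_n^jk^{-1}$ for some sufficiently negative $n$.
By Lemma~\ref{lm:barbell}\ref{bb:null} there is a smooth isotopy $\theta^\tau$ from $\theta^0=\id$ to $\theta^1=\theta$, supported in a compact set $\Sigma\subset\{0<|x|\leq1\}$.
The maps $\theta_i=A^i\theta A^{-i}$ have disjoint supports, and
\begin{equation}\label{equ:prod}
     \prod_{i\in\bZ}\theta_i=k\,\delta^jk^{-1}.
\end{equation}
Let $\chi\colon\bR^d\to[0;1]$ be smooth, equal to $1$ near $0$ and supported in $\{|y|\leq1\}$.
For a large integer $N$ define
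\[
     b(x,y)=\bigl(A^{-N}\theta^{\chi(y)}A^Nx,\ y\bigr),
     \qquad g=f\circ b,
\]
where $b$ is extended to $M$ by the identity.
It is supported in $\Sigma_N=A^{-N}\Sigma\times\{|y|\leq1\}$, is smoothly isotopic to $\id_M$, and tends to $\id_M$ uniformly as $N\to\infty$.

As long as the $g^m$-orbit of $(x,y)$ stays in $Q$, it is given by
\begin{equation}\label{equ:orbit}
    g^{mi}(x,y)=\bigl(A^{i-N}\xi_i,\ C^iy\bigr),
    \qquad \xi_0=A^Nx,\quad \xi_{i+1}=A^{-i}\theta^{\chi(C^iy)}A^i\xi_i .
\end{equation}
Write $\xi_i=\gamma_{y,i}(\xi_0)$.
The diffeomorphisms $\gamma_{y,i}$ do not depend on $N$ and preserve the unit ball.
There is $i_0$ such that $\chi(C^iy)=1$ for $i\geq i_0$ and $|y|\leq2$, and then $\gamma_{y,i+1}=\theta_{-i}\circ\gamma_{y,i}$.
The supports of the $\theta_{-i}$ are disjoint and tend to $0$, so we get the following.
\begin{itemize}
\item[$(*)$]
For each compact $\Sigma'\subset\bR^4\setminus0$, the maps $(\xi,y)\mapsto\gamma_{y,i}^{\pm1}(\xi)$, $i\geq0$, are uniformly Lipschitz on $\Sigma'\times\{|y|\leq2\}$ and take values in one compact subset of $\bR^4\setminus0$.
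\end{itemize}

\smallskip
2) \emph{For large $N$ the map $g$ is hyperbolic, with an expansivity constant independent of $N$.}
Fix a metric adapted to $f$, the norm $\max(|v^u|,|v^s|)$, and the cones
\[
    \mathcal{C}^u=\{|v^s|\leq|v^u|\},\qquad \mathcal{C}^s=\{|v^u|\leq|v^s|\},
\]
which together cover $TM$.
The \emph{chord} of two close points $z,z'$ is the vector $\exp_z^{-1}z'$.
Fix $\Lambda>1$ close to $1$.
Call a transition from one pair of points to another \emph{good} if the following two conditions hold:
\begin{itemize}
\item if the initial chord is in $\mathcal{C}^u$, then the final chord is in $\mathcal{C}^u$ and at least $\Lambda$ times longer;
\item if the final chord is in $\mathcal{C}^s$, then the initial chord is in $\mathcal{C}^s$ and at least $\Lambda$ times longer.
\end{itemize}
For small $\varepsilon_0$, every step of $f$ on a pair of $\varepsilon_0$-close points is good.

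Consider two $g$-orbits which are $\varepsilon_0$-close at all times, taking forward orbits if $f$ is expanding.
Call a time a \emph{hit} if one of the two points is then in $\Sigma_N$.
Suppose $0$ is a hit.
By~\eqref{equ:orbit}, one of the orbits is in $\{|x|\leq1,|y|\leq1\}$ at the times $0,m,\ldots,Nm$.
So for small $\varepsilon_0$ the other is in $Q$ at these times, and~\eqref{equ:orbit} holds for both.

By $(*)$, the final coordinate $x_N=\xi_N$ of the first orbit lies in a fixed compact subset of $\bR^4\setminus0$.
Decreasing $\varepsilon_0$ independently of $N$, we get the same for the second orbit.
Applying $(*)$ to the inverse maps, we see that all $\xi_i$, $0\leq i\leq N$, of both orbits lie in a compact subset of $\bR^4\setminus0$ independent of $N$.
This has two consequences.

First, $A^i\xi_i\notin\Sigma$ for $i_1<i\leq N$, where $i_1$ does not depend on $N$.
So all hits in $[0;Nm]$ belong to $[0;i_1m]$.
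For $N>2i_1$ the hits therefore form well separated clusters.
The \emph{blocks} of $Nm$ steps starting at the first hit of each cluster do not overlap and contain all hits.
Outside the blocks both points are moved by $f$.

Second, let $(\Delta x_0,\Delta y_0)$ and $(\Delta x_N,\Delta y_N)$ be the coordinate differences of the two points at the ends of a block.
Then by $(*)$, with a constant $\kappa$ independent of $N$,
\begin{equation}\label{equ:block}
    |\Delta x_0|\leq\kappa\,a^N\bigl(|\Delta x_N|+|\Delta y_0|\bigr),
    \qquad
    |\Delta y_N|\leq a^N|\Delta y_0| .
\end{equation}
If the initial chord is in $\mathcal{C}^u$, then $|\Delta y_0|=O(|\Delta x_0|)$.
So~\eqref{equ:block} shows that $|\Delta x_0|$, $|\Delta y_0|$ and $|\Delta y_N|$ are $O(a^N|\Delta x_N|)$.
If the final chord is in $\mathcal{C}^s$, then $|\Delta x_N|=O(|\Delta y_N|)$.
So $|\Delta x_N|$, $|\Delta y_N|$ and $|\Delta x_0|$ are $O(a^N|\Delta y_0|)$.
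Hence for large $N$ every block is a good transition.

Thus the pair of orbits splits into good transitions.
A non-zero chord would then grow without bound in forward or backward time.
So the two orbits coincide, and $\varepsilon_0$ is an expansivity constant for $g$.
The same argument applies to tangent vectors along a single orbit, with~\eqref{equ:block} read for differentials.
As the blocks have bounded length, the cone criterion shows that $g$ is hyperbolic.

\smallskip
3) \emph{The conjugacy.}
The shadowing lemma for $f$ gives a continuous map $\pi\colon M\to M$ with $\pi\circ g=f\circ\pi$, which tends to $\id_M$ as $N\to\infty$.
By uniqueness of shadowing, $\pi(p)=p$.
If $\pi(z)=\pi(z')$ and $N$ is large, then the $g$-orbits of $z$ and $z'$ are $\varepsilon_0$-close, so $z=z'$.
Hence $\pi$ is a homeomorphism, and we put $h=\pi^{-1}$.

\smallskip
4) \emph{The class of the conjugacy.}
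On the plane $\{y=0\}$ the map $g^m$ equals $\phi=A\circ\theta_{-N}$.
Its inverse sends the unit ball $D$ of this plane into itself.
So each point of $\pi(D)$ has a backward $f^m$-orbit in $Q$.
It follows that $\pi(D)\subset\{y=0\}$ and $\pi\circ\phi^{-1}=A^{-1}\circ\pi$ on $D$.

Put $q=\prod_{i\leq-N}\theta_i^{-1}$.
Then $A^{-1}qA=\theta_{-N}\,q$, that is, $q\circ A=\phi\circ q$.
Hence $\pi\circ q$ is an embedding of $D$ which fixes $0$ and commutes with $A^{-1}$.
It extends uniquely to a homeomorphism $\eta$ of $\bR^4$ commuting with $A$.
As $N\to\infty$, both $\pi$ and $q$ tend to the identity uniformly on $D$.
Therefore, by Section~\ref{sect:G}, $k^{-1}\eta k$ belongs to the identity path component of $\GG$ for large $N$.

Near $0$ we have $\phi=A$, and by~\eqref{equ:prod}
\[
    h\circ k=q\circ\eta^{-1}\circ k=k\circ\delta^{-j}\circ(k^{-1}\eta k)^{-1}.
\]
Thus $c(g,h)=[A,k]\cdot\delta^{-j}$.
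This proves Lemma~\ref{lm:insert} and Theorem~\ref{th:main}.
\end{proof}

\section{Source--sink diffeomorphisms of the sphere}\label{sect:sphere}

\subsection{Proof of Theorem~\ref{th:sphere}}
Regard $t$ as a source--sink diffeomorphism of $S^4=\bH\cup\{\infty\}$.
For $j\in\bZ$ put
\[
     f_j=t\circ\beta_0^j,\qquad q_j=\prod_{n>0}\beta_n^j .
\]
Then $q_j$ is a homeomorphism of $S^4$ which equals the identity near $0$ and $\delta^j$ near $\infty$.
Moreover, $q_j\circ t=f_j\circ q_j$, and $f_j=t$ near both poles.
Hence $f_j$ is a source--sink diffeomorphism.
It is smoothly isotopic to the identity by Lemma~\ref{lm:barbell}\ref{bb:null}.

Now the whole group $\GG$ commutes with the model $t$, so we have to compare the two poles.
The inversion $\iota(x)=x^{-1}$ conjugates $t$ to $t^{-1}$, and $\gamma\mapsto\iota\gamma\iota$ is an automorphism of the topological group $\GG$.
For a source--sink diffeomorphism $g$ and a homeomorphism $h$ with $h\circ t=g\circ h$ put
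\[
    c_0(g,h)=[\,g,\ h\,],\qquad c_\infty(g,h)=[\,g^{-1},\ h\circ\iota\,],
\]
where the germs are taken at the source and at the sink of $g$ respectively.
Define
\[
    S(g)=\{\,c_\infty(g,h)\mid h\circ t=g\circ h,\ \ c_0(g,h)=[t,\id]\,\}\subset\Pi .
\]

\emph{The set $S(g)$ has at most four elements.}
The conjugacies $h$ form at most two cosets of $\GG$, according to orientation.
For $\gamma\in\GG$ we have
\[
    c_0(g,h\gamma)=c_0(g,h)\cdot\gamma,
    \qquad
    c_\infty(g,h\gamma)=c_\infty(g,h)\cdot\iota\gamma\iota .
\]
By Theorem~\ref{th:lin}\ref{lin:stab}, in each coset the condition on $c_0$ leaves at most two classes $[\gamma]$.

\emph{The set $S(g)$ depends only on the equivalence class of $g$.}
It is preserved by $C^1$ conjugacies, see Section~\ref{sect:manifolds}.
Let $g_s$ be a path of source--sink diffeomorphisms and $h_0$ a conjugacy from $t$ to $g_0$.
By Theorem~\ref{th:lin}\ref{lin:family} there is a family $k_s$ of markings of the sources of $g_s$.
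Composing it with an element of $\GG$, we can assume that $k_0$ is the germ of $h_0$.
The formula $h_s(x)=g_s^nk_st^{-n}(x)$, $n\gg0$, extends $k_s$ to a conjugacy on $S^4$ sending $\infty$ to the sink.
The family $h_s$ is continuous, also at $\infty$, since the iterates of the compact sets $h_s(\{1\leq|x|\leq2\})$ tend to the sink uniformly in $s$.
Hence $c_0(g_s,h_s)$ and $c_\infty(g_s,h_s)$ are constant.

Finally, the conjugacy $q_j$ shows that $[t,\id]\cdot\iota\delta^j\iota\in S(f_j)$.
By Theorems~\ref{th:delta} and~\ref{th:lin}\ref{lin:stab}, these classes form an infinite set.
So the finite sets $S(f_j)$ take infinitely many values, and the theorem follows.
\qed

\subsection{Concluding remarks}
\begin{enumerate}[wide, label={\arabic*)}, itemsep=1ex]
\item
The affine model was used to find a suitable periodic point and to control the centralizer in Lemma~\ref{lm:S}.
Lemma~\ref{lm:insert} itself holds for every smooth hyperbolic map with $\dim E^u=4$, linearized near a periodic point as in Lemma~\ref{lm:periodic}.

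\item
The sets $U_{2n}$ are pairwise disjoint, and so are the sets $U_{2n+1}$.
Hence $\delta$ is isotopic to the identity among homeomorphisms commuting with $t^2$.
So our invariant gives no obstruction for the squares $f_j^2$.

\item
We do not obtain a complete list of components.
Also, Theorem~\ref{th:sphere} concerns arcs without bifurcations.
It does not decide whether the maps $f_j$ can be joined by stable arcs with finitely many bifurcations in the sense of~\cite{MNP}.
\end{enumerate}

\end{document}
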